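\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\textbf{Uniqueness and two dimensional symmetry of the triple junction in a phase separation problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the positive solutions of $\Delta u_i=u_i\sum_{j\neq i}u_j^2$ in $\R^n$ that grow at most like $|x|^{3/2}$, for all $n\geq2$ and any number of components. Besides the one dimensional solution there is exactly one, up to rigid motions and scaling. It has three components, depends on two variables, and has the symmetries of an equilateral triangle. No minimality, stability, monotonicity or symmetry is assumed. The proof combines an improvement of flatness estimate near a triple junction with a moving plane argument for a system which is not cooperative.
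\end{abstract}

\section{Introduction}

This paper is concerned with entire solutions $u=(u_1,\dots,u_k)$, $k\geq2$, of the phase separation system
\begin{equation}\label{eq}
\Delta u_i=u_i\sum_{j\neq i}u_j^2,\qquad u_i>0\quad\text{in }\R^n,\qquad i=1,\dots,k.
\end{equation}
K. Wang \cite{W1,W2} proved that for $k=2$ every solution with linear growth is one dimensional. Soave and Terracini \cite{ST} showed that the next possible growth rate is $3/2$, and that it forces $k=3$. A planar solution with this rate had been constructed under a symmetry constraint by Berestycki, Terracini, Wang and Wei \cite{BTWW}. We prove that there is no other, in any dimension.

Write $x=(x_1,x_2,x'')$, $\zeta=x_1+ix_2=re^{i\phi}$ and $\Sigma=\{r=0\}$. Let
\[
S_1=\{0<\phi<\tfrac{2\pi}3\},\quad S_2=\{-\tfrac{2\pi}3<\phi<0\},\quad S_3=\{\tfrac{2\pi}3<\phi<\tfrac{4\pi}3\},
\]
and let $\Gamma_{ij}=\partial S_i\cap\partial S_j$. The model at infinity is the map $Y$ with components $Y_i=|\Im\zeta^{3/2}|\chi_{S_i}$ for $i\le 3$, and $Y_i=0$ for $i>3$.

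\begin{thm}\label{main}
For $n=2$ and $k=3$, system \eqref{eq} has exactly one solution $Y^*$ with $Y^*-Y=O((1+r)^{2/5})$. Moreover, for each $n\geq2$ there is $\gamma_n>3/2$ with the following property. If $u$ solves \eqref{eq} and
\[
u_1(x)+\dots+u_k(x)\leq C(1+|x|)^\gamma\quad\text{for some }\gamma<\gamma_n,
\]
then one of the following holds.
\begin{enumerate}
\item[(i)] $k=2$ and $u$ is one dimensional.
\item[(ii)] $k=3$ and, after a rigid motion and a scaling $u\mapsto\lambda u(\lambda\,\cdot)$,
\[
u(x)\equiv Y^*(x_1,x_2).
\]
\end{enumerate}
\end{thm}

By uniqueness $Y^*$ has all the symmetries of $Y$, and it is the solution of \cite{BTWW} up to a rigid motion and a scaling. It also minimizes the energy under compactly supported perturbations (Remark \ref{minimal}). In the plane one can take $\gamma_2=2$, and this is sharp because of the solutions with quadratic growth in \cite{BTWW}. The theorem seems to be new even for $n=2$, and even for minimizers.

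System \eqref{eq} describes the blow up limits of the singularly perturbed problem
\begin{equation}\label{eqk}
\Delta u_i=\kappa u_i\sum_{j\neq i}u_j^2,\qquad u_i>0,
\end{equation}
as $\kappa\to+\infty$; see \cite{BLWZ,NTTV}. Soave and Zilio \cite{SZ} used Wang's theorem to identify the profile at regular points of the limiting interface, and left the singular points open. Theorem \ref{main} gives the profile and its exact scale at triple points.

\begin{thm}\label{local}
Let $u_\kappa$ be solutions of \eqref{eqk} in $B_1$ which converge locally uniformly to $u_\infty$ as $\kappa\to+\infty$. Assume that $\rho^{-3/2}u_\infty(\rho x)\to Y(x)$ locally uniformly as $\rho\to0$. Then along a subsequence there are points $p_\kappa\to0$ such that
\[
\kappa^{3/10}u_\kappa(p_\kappa+\kappa^{-1/5}x)\to(Y^*(x_1,x_2),0,\dots,0)\quad\text{in }C^2_{loc}(\R^n).
\]
\end{thm}

By the work of Ognibene and Velichkov \cite{OV} on the limit problem, the assumption holds at every point of frequency $3/2$, up to a rotation, a relabelling and a constant factor. The exponent $3/10$ appears in \cite{SZ} with an arbitrarily small loss.

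The first ingredient of the proof is an improvement of flatness estimate near $Y$. As in \cite{W2}, we obtain it by harmonic approximation. However, a translation changes $Y$ by $r^{1/2}$, so we must approximate $u$ with an error of lower order than this. An energy excess does not seem precise enough. We work with the uniform norm and barriers instead, in the spirit of Savin \cite{Sa} and De Silva \cite{DS}. The scheme of the blow up near $\Sigma$ goes back to Simon \cite{Si}. Concentration on $\Sigma$ is excluded by an approximate form of the subharmonicity of the distance between harmonic maps into a tree \cite{GS}.

The second ingredient is a comparison principle. For $k=2$ the system becomes cooperative after a change of sign, and the moving plane method \cite{Se,Tr} applies; see Farina and Soave \cite{FS}. For $k=3$ no change of signs does this. We observe that the relation
\begin{equation}\label{order}
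u_1+u_2\geq u_1'+u_2',\qquad u_1-u_2\geq|u_1'-u_2'|,\qquad u_3\leq u_3'
\end{equation}
between two solutions nevertheless obeys a maximum principle. When $u'$ is a reflection of $u$, the absolute value produces one more inequality, which carries a Neumann condition on the moving plane. This gives the reflection symmetry. Uniqueness then follows by sliding along the mirror. The argument uses that the coupling constants in \eqref{eq} are equal.

Triple junctions have been studied extensively for the vector Allen--Cahn equation; see \cite{AG,SS,G}. Those works concern minimizers in the plane, and we do not use them.

Throughout the paper, $|u|=\sum|u_i|$, $\hat u_i=u_i-\sum_{j\neq i}u_j$, and $f^\pm=\max\{\pm f,0\}$. We write $X=(x_2^+,x_2^-,0,\dots,0)$ for the model of a flat interface. Rigid motions may reverse orientation. The letter $C$ denotes positive constants which may change from line to line.

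\section{The improvement of flatness}

We start from the following combination of known results.

\begin{thm}\label{known}
There is $\gamma_n>3/2$ such that, for $u$ as in Theorem \ref{main}, either (i) holds, or $k=3$ and there are $\mu(R)=R^{o(1)}$ and orthogonal maps $O_R$ with
\[
\sup_{B_1}\Big|\frac{u(Rx)}{\mu(R)R^{3/2}}-Y(O_Rx)\Big|\to0\quad\text{as }R\to+\infty.
\]
\end{thm}

Indeed, let $H(R)=R^{1-n}\int_{\partial B_R}\sum u_i^2$. By \cite[Section 1]{ST}, $H(R)=R^{2d+o(1)}$, where $d\leq\gamma$ is the limit of the Almgren frequency. Every sequence $R\to\infty$ has a subsequence along which $H(R)^{-1/2}u(R\,\cdot)$ converges locally uniformly to a map $v\not\equiv0$, homogeneous of degree $d$, with $v_iv_j=0$ for $i\ne j$. The same paper shows that $d=1$ implies (i), by reduction to \cite{W2}, that $d=3/2$ implies $k=3$, and that $2d$ is an integer if $n=2$.

By \cite{DWZ} (see also Remark \ref{classS}), $v$ satisfies $\Delta v_i\geq0$ and $\Delta\hat v_i\leq0$. For such maps, \cite[Theorem 1.1 and Section 3]{OV} state that $d\in\{1,3/2\}\cup[\gamma_n,\infty)$ for a dimensional constant $\gamma_n>3/2$, and that for $d=3/2$ the map $v$ is a multiple of a rotation of $Y$. Theorem \ref{known} follows.

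Our decay estimate is the following. Its proof is given in Sections \ref{sec:barrier} and \ref{sec:blowup}.

\begin{thm}\label{decay}
Let $Z=X$ and $d=1$, or $Z=Y$ and $d=3/2$. There is $C_0=C_0(n,k)$ such that for every $\theta\in(0,1/8)$ there is $\eps_0>0$ with the following property. If $u$ solves \eqref{eqk} in $B_1$ and
\[
\sup_{B_1}|u-Z|\leq\eps,\qquad\kappa^{-9/40}\leq\eps\leq\eps_0,
\]
then there are $\mu>0$ and a rigid motion $T$ with $|\mu-1|+\sup_{B_1}|Tx-x|\leq C_0\eps$ and
\[
\sup_{B_\theta}|u-\mu Z\circ T|\leq C_0\theta^{d+1}\eps.
\]
\end{thm}

We draw two consequences.

\begin{thm}\label{asym}
In the second case of Theorem \ref{known}, after a rigid motion and a scaling there is $K$ such that
\begin{equation}\label{AK}
|u-Y|\leq K(1+r)^{2/5}\quad\text{in }\R^n.
\end{equation}
\end{thm}

\begin{proof}
By a \emph{cone} we mean a map $\mu Y\circ T$, with amplitude $\mu>0$ and spine $T^{-1}\Sigma$. The cones form a manifold of dimension $2n$. Its tangent vectors at $Y$ correspond bijectively to the variations
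\begin{equation}\label{jacobi}
\Im\big[(\alpha_0+\alpha_1\cdot x'')\zeta^{1/2}+\alpha_2\zeta^{3/2}\big],\qquad\alpha_0,\alpha_2\in\mathbb C,\quad\alpha_1\in\mathbb C^{n-2},
\end{equation}
of $\Im\zeta^{3/2}$. Cones which converge to $Y$ in $B_1$ converge in this manifold. Hence, if $Z$ is a cone and $e=\sup_{B_1}|Z-Y|$ is small, then
\begin{equation}\label{param}
Z=\mu Y\circ T\quad\text{with}\quad|\mu-1|+\sup_{B_1}|Tx-x|\leq Ce.
\end{equation}
Suppose that $Z$ is a cone of amplitude $\mu$, that $p$ lies on its spine, and that $|u-Z|\leq e$ in $B_R(p)$. The map $u(p+R\,\cdot)/(\mu R^{3/2})$ solves \eqref{eqk} with $\kappa=\mu^2R^5$. So Theorem \ref{decay} applies whenever
\begin{equation}\label{range}
\mu^{11/20}R^{3/8}\leq e\leq\eps_0\mu R^{3/2}.
\end{equation}

\emph{Step 1.} Let $E(R)=\inf_Z\sup_{B_R}|u-Z|$, the infimum being over all cones. Fix $\theta$ such that $\vartheta=\theta/4$ satisfies $2C_0\theta^{5/2}\leq\vartheta^2$. Let $e=2\max\{E(R),R^{2/5}\}$ and choose $Z$ with $|u-Z|\leq e$ in $B_R$.

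By Theorem \ref{known} and \eqref{param}, the amplitude of $Z$ is $(1+o(1))\mu(R)$, and its spine contains a point $p$ with $|p|=o(R)$. For large $R$ condition \eqref{range} holds on $B_{R/2}(p)$, and we get
\[
E(\vartheta R)\leq\vartheta^2\max\{E(R),R^{2/5}\}.
\]
Thus $E(R)\leq\max\{\vartheta^{2j}E(\vartheta^{-j}R),R^{2/5}\}$ for all $j$. Since $E(R)=o(R^2)$, it follows that $E(R)\leq R^{2/5}$ for large $R$.

\emph{Step 2.} For large $j$ choose cones $Z_j=\mu_jY\circ T_j$ with $|u-Z_j|\leq2\cdot2^{2j/5}$ in $B_{2^j}$. By \eqref{param} we can choose the $T_j$ successively so that
\[
|\mu_{j+1}/\mu_j-1|\leq Ce_j,\qquad|T_{j+1}x-T_jx|\leq Ce_j(2^j+|x|),\qquad e_j=2^{-11j/10}/\mu_j.
\]
Since $\mu_j=2^{o(j)}$, we have $\mu_j\to\mu>0$. Then $T_j\to T$, and $|T-T_j|\leq C2^{-j/10}$ in $B_{2^j}$. Hence $|Z_j-\mu Y\circ T|\leq C2^{2j/5}$ in $B_{2^j}$. After a rigid motion and a scaling we obtain $|u-Y|\leq C(1+|x|)^{2/5}$.

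\emph{Step 3.} By Step 2 there is $K\geq1$ such that, for all $p\in\Sigma$ and $R\geq1+|p|$,
\begin{equation}\label{ind}
\sup_{B_R(p)}|u-Y|\leq KR^{2/5}.
\end{equation}
Suppose that \eqref{ind} holds for some $p\in\Sigma$ and some large $R$. Apply Theorem \ref{decay} with $\eps=KR^{-11/10}$. If $C_0\eps\leq\theta$, then $|\mu Y\circ T-Y|\leq C\theta^{1/2}\eps$ in $B_\theta$. So $|u-Y|\leq C\theta^{1/2}KR^{2/5}$ in $B_{\theta R}(p)$.

For a small fixed $\theta$, this gives \eqref{ind} with $\theta R$ in place of $R$. Therefore \eqref{ind} holds for all $R\geq R_0$, with $R_0$ independent of $p$. This proves \eqref{AK}.
\end{proof}

\begin{prop}\label{iterate}
Let $Z,d$ be as in Theorem \ref{decay}, and let $\rho_\kappa=\kappa^{-1/(2d+2)}$. There are $\eps_1>0$ and $C$ such that the following holds. If $u$ solves \eqref{eqk} in $B_1$, $\kappa\geq C$ and $\sup_{B_1}|u-Z|\leq\eps\leq\eps_1$, then there is $p$ with $|p|\leq C(\eps+\rho_\kappa^{1/2})$ and
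\[
\sup_{|x|\leq\rho}|u(p+x)-Z(x)|\leq C\big(\eps+(\rho_\kappa/\rho)^{1/2}\big)\rho^d\quad\text{for }C\rho_\kappa\leq\rho\leq\tfrac12.
\]
If $Z=X$ and $u_1(0)=u_2(0)$, we can take $p=0$.
\end{prop}

\begin{proof}
Fix $\theta$ such that $\vartheta=\theta/2$ satisfies $8C_0\theta^{d+1}\leq\vartheta^d$. Put $\eta_j=2^{-j}\eps+(\rho_\kappa\vartheta^{-j})^{1/2}$, and let $J$ be the last index with $\rho_\kappa\vartheta^{-J}\leq\eps_1^2$. Then $\eta_{j+1}\geq\eta_j/2$ and $\sum_{j\leq J}\eta_j\leq C\eps_1$. Starting from $u^0=u$, we construct for $j\leq J$ maps
\[
u^j(x)=\mu_j^{-1}\vartheta^{-jd}u(p_j+\vartheta^jO_jx),\qquad\sup_{B_1}|u^j-Z|\leq\eta_j,
\]
where $O_j$ is orthogonal and
\[
|\mu_{j+1}-\mu_j|+|O_{j+1}-O_j|+\vartheta^{-j}|p_{j+1}-p_j|\leq C\eta_j.
\]
The parameter of $u^j$ is $\kappa_j=\mu_j^2(\vartheta^j/\rho_\kappa)^{2d+2}$, so $\kappa_j^{-9/40}\leq C(\rho_\kappa\vartheta^{-j})^{9/10}\leq\eta_j$ for small $\eps_1$. Theorem \ref{decay} gives $\mu$ and $T$, and we set $u^{j+1}(x)=\mu^{-1}\vartheta^{-d}u^j(T^{-1}(\vartheta x))$.

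Take $p=p_J$. Then $|p-p_j|\leq C\vartheta^j\eta_j$ and $|\mu_j-1|+|O_j-I|\leq C(\eps+(\rho_\kappa\vartheta^{-j})^{1/2})$. The estimate follows by choosing $j$ with $\vartheta^{j+1}<2\rho\leq\vartheta^j$.

If $Z=X$ and $u_1^j(0)=u_2^j(0)$, then $|\mu(T0)_2|\leq C_0\theta^2\eta_j$. Replacing $T$ by its linear part at most doubles the error, so we can keep $p_j=0$.
\end{proof}

\section{Some a priori estimates}

For solutions of \eqref{eqk} we write $\omega=\kappa^{-1/4}$, which is the width of a flat transition layer.

\begin{lem}\label{seg}
Let $u$ solve \eqref{eqk} in $B_1$ with $|u|\leq M$, and let $\kappa\geq\kappa_0(n,k,M)$. If $p\in \overline{B}_{3/4}$ and $u_i(p)\geq\omega^{0.98}$, then
\[
u_i\geq\tfrac12u_i(p)\quad\text{and}\quad\sum_{j\neq i}u_j\leq\omega^{20}\quad\text{in }B_{\omega/2}(p).
\]
\end{lem}

\begin{proof}
For every exponent less than $1$, the H\"older norm of $u$ in $B_{7/8}$ is bounded independently of $\kappa$ \cite[Theorem 1.1]{STTZ}. Using the exponent $0.99$, we get $u_i\geq u_i(p)/2$ in $B_\omega(p)$. There $\Delta u_j\geq\frac14\omega^{-2.04}u_j$ for $j\neq i$. Comparison with a sum of hyperbolic cosines gives $u_j\leq C\exp(-\omega^{-0.02}/C)$ in $B_{\omega/2}(p)$.
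\end{proof}

From now until the proof of Theorem \ref{main}, $k=3$. Let $\A_K$ be the set of solutions of \eqref{eq} that satisfy \eqref{AK}. It is invariant under the symmetries of $Y$, including translations along $\Sigma$. It is compact in $C^2_{loc}$, since limits are positive by the strong maximum principle. All estimates below are uniform on $\A_K$.

\begin{lem}\label{small}
For each $t>0$ there is $R$ such that $u_j(x)\leq r^{-20}$ whenever $u\in\A_K$, $r\geq R$ and $\dist(x,S_j)\geq t$.
\end{lem}

\begin{proof}
Suppose first that $x\in S_i$, $i\neq j$, is at distance at least $t$ from $\partial S_i$. Then $u_i(x)\geq tr^{1/2}/C$ by \eqref{AK}. Rescale the ball of radius $2r$ centered at the point of $\Sigma$ nearest to $x$, so that $\kappa=(2r)^5$. Lemma \ref{seg} gives $u_j(x)\leq r^{-23}$.

Otherwise $x$ is within distance $t$ of the interface opposite to $S_j$. In $B_{r/10}(x)$ the subharmonic function $(u_j-Cr(x)^{-23})^+$ then vanishes outside a slab of width $2t$. By the mean value inequality there is $L=L(n,t)$ such that its supremum on $B_\rho(x)$ is at most half its supremum on $B_{\rho+L}(x)$. So it is exponentially small at $x$.
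\end{proof}

We now change unknowns. Put
\[
a=u_1+u_2,\quad b=u_1-u_2,\quad c=u_3,\quad q=\tfrac14(a^2-b^2),\quad s^2=\tfrac12(a^2+b^2).
\]
Then
\begin{equation}\label{abc}
\Delta a=(c^2+q)a,\qquad\Delta b=(c^2-q)b,\qquad\Delta c=s^2c.
\end{equation}
In $\{x_2\geq0\}$ let $h=\Im\zeta^{3/2}$ with $0\leq\phi\leq\pi$. There, for $u\in\A_K$,
\begin{equation}\label{ab}
|a-h^+|+|b-h^+|+|c-h^-|\leq C(1+r)^{2/5}.
\end{equation}
Also $\nabla h=\frac32r^{1/2}(\sin\frac\phi2,\cos\frac\phi2,0)$, so
\begin{equation}\label{dh}
\partial_1h\geq\tfrac34x_2r^{-1/2},\qquad\partial_2h\geq\tfrac34x_2r^{-1/2}.
\end{equation}

Let $u'$ be a second solution, with corresponding quantities $a',b',c',q',s'$. The failure of \eqref{order} is measured by
\[
f=\max\{0,\ a'-a,\ b'-b,\ -b'-b\},\qquad g=(c-c')^+.
\]

\begin{lem}\label{coop}
In the sense of distributions,
\begin{align}
\Delta f&\geq\big(c^2-u_2(u_1+a')\big)f-2a'c\,g\,\chi_{\{f>0\}},\label{df}\\
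\Delta g&\geq s^2g-2a'c\,f\,\chi_{\{g>0\}}.\label{dg}
\end{align}
If $f=g=0$ in a domain, then each of the functions
\begin{equation}\label{four}
\Phi=a-a',\quad b-b',\quad b+b',\quad c'-c
\end{equation}
is nonnegative there and satisfies $\Delta\Phi\leq C\Phi$, with $C$ locally bounded up to the boundary.
\end{lem}

\begin{proof}
By Kato's inequality it suffices to estimate, at each point, the Laplacian of a function that realizes the maximum.

Suppose $f=a'-a>0$. Then $b'^2-b^2\leq f(a+a')=a'^2-a^2$, so $q'\geq q$. Hence
\[
\Delta(a'-a)\geq c'^2a'-c^2a=c^2f-(c^2-c'^2)a'\geq c^2f-2a'cg.
\]

Suppose $f=|b'|-b>0$. After exchanging $u_1'$ and $u_2'$ if necessary, $b'\geq0$. The inequality $a'-a\leq b'-b$ says that $u_2'\leq u_2$. Since $qb=u_2(u_2+b)b$,
\[
q'b'-qb\leq u_2(u_2+b')b'-u_2(u_2+b)b=u_2(u_1+b')f.
\]
As before, $c'^2b'-c^2b\geq c^2f-2a'cg$. This proves \eqref{df}.

Where $g>0$ we have $\Delta(c-c')=s^2g-(s'^2-s^2)c'$ and $s'^2-s^2\leq2a'f$. This proves \eqref{dg}.

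For the last claim, write the first two equations of \eqref{abc} as $\Delta a=G_1(a,b,c)$ and $\Delta b=G_2(a,b,c)$. If $f=g=0$, then $b\geq|b'|$, and
\[
G_1(a',b',c')\geq G_1(a',b,c),\qquad G_2(a,b,c)\leq G_2(a',b,c'),\qquad s'\leq s.
\]
Now use that $G_1,G_2$ are locally Lipschitz and that $G_2$ is odd in $b$.
\end{proof}

The next lemma is needed where a moving plane crosses the layer along $\Gamma_{13}$. It rests on Wang's theorem.

\begin{lem}\label{cross}
There is $t_0>0$ with the following property. Let $u\in\A_K$, and let $x,x'$ be within distance $t_0$ of $\Gamma_{13}$, with $r(x)\geq1/t_0$ and $x-x'$ a positive multiple of $e_2$. Then either $c(x)\leq c(x')$, or both $a(x)\geq a(x')$ and $b(x)\geq|b(x')|$.
\end{lem}

\begin{proof}
Take counterexamples $u^m,x_m,x_m'$ with $t_0\to0$, and let $r_m=r(x_m)$. By \eqref{AK}, the line through $x_m$ and $x_m'$ contains a point $p_m$ with $u_1^m(p_m)=u_3^m(p_m)$ and $|p_m-x_m|\to0$. The maps $v^m=u^m(p_m+\cdot)/(\frac32r_m^{1/2})$ solve \eqref{eqk} with $\kappa_m=\frac94r_m$. They converge uniformly in $B_1$ to
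\[
X^\nu=((\nu\cdot x)^+,0,(\nu\cdot x)^-),\qquad\nu=\tfrac{\sqrt3}2e_1+\tfrac12e_2.
\]
Put $\rho_m=\max\{|x_m-p_m|,|x_m'-p_m|,\kappa_m^{-1/4}\}$ and $w^m=v^m(\rho_m\,\cdot)/\rho_m$. The parameter of $w^m$ is $\kappa_m\rho_m^4\geq1$, and $w_2^m\to0$ by Lemma \ref{small}. Along a subsequence the two rescaled points converge to $ye_2$ and $y'e_2$, with $y\geq y'$. We apply Proposition \ref{iterate} to $v^m$, with $p=0$.

If $\kappa_m\rho_m^4$ is bounded, a subsequence of $w^m$ converges in $C^2_{loc}$ to an entire solution $(w_1,0,w_3)$ with $|w-X^\nu|=O(|x|^{1/2})$ at infinity. By \cite[Theorem 1.1]{W2}, a two component solution with linear growth is one dimensional. So $w_3$ is a positive, strictly convex function of $\nu\cdot x$, sublinear at $+\infty$. Hence $\partial_2w_3<0$, and $c(x_m)<c(x_m')$ for large $m$.

If $\kappa_m\rho_m^4\to\infty$, then $y=1$ or $y'=-1$. Moreover $w^m\to X^\nu$ locally uniformly and, by Lemma \ref{seg}, in $C^1_{loc}$ away from $\{\nu\cdot x=0\}$. For large $m$, the second alternative of the lemma holds if $y=1$, and the first holds if $y'=-1$. This follows from the uniform convergence when $y>y'$, and from the $C^1$ convergence when $y=y'$. In all cases we have a contradiction.
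\end{proof}

\section{Reflection symmetry}

For $\lambda>0$ let $H_\lambda=\{x_2>\lambda\}$ and $x^\lambda=(x_1,2\lambda-x_2,x'')$. In this section $u\in\A_K$, $u'(x)=u(x^\lambda)$, and $F_\lambda=f+g$ on $\overline{H}_\lambda$.

\begin{lem}\label{far1}
For each $\lambda_0>0$ there is $R$ such that the following holds for all $\lambda\geq\lambda_0$. If $F_\lambda=0$ in $H_\lambda\cap\{r\leq R\}$, then $F_\lambda\equiv0$.
\end{lem}

\begin{proof}
We first choose a small $\tau=\tau(n)>0$, and then $R$ large. Consider $x\in H_\lambda$ with $r\geq R$, and let $x^*=(x_1,|2\lambda-x_2|,x'')$. Note that $r(x^*)\leq r$. By Lemma \ref{small}, $u_2(u_1+a')\leq r^{-15}$ at $x$.

\emph{Step 1: at $x$, either $a'c\leq r^{-15}$ or $fg=0$.} Suppose $a'c>r^{-15}$, so that $a',c>r^{-17}$. Write $o(1)$ for quantities which tend to $0$ as $R\to\infty$. By Lemma \ref{small}, $x$ is within distance $o(1)$ of $S_3$. Then $x_1\leq-r/3$ and $r(x^*)\geq r/3$. By the same lemma, $x^*$ is within distance $o(1)$ of $S_1$.

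Now $x^*$ lies below $x$, while in $\{x_2>0\}$ the sector $S_1$ lies above $S_3$. So both points are within distance $o(1)$ of $\Gamma_{13}$, and $|x-x^*|=2\min\{\lambda,x_2-\lambda\}=o(1)$. Since $\lambda\geq\lambda_0$, this forces $x^*=x^\lambda$. Lemma \ref{cross} gives $fg=0$.

\emph{Step 2.} Let $G$ be the set of points of $H_\lambda\cap\{r\geq R\}$ at distance at least $\tau r$ from $\partial H_\lambda\cup\Gamma_{13}$. On $G$, using \eqref{dh},
\[
h(x)-h(x^*)\geq\tfrac32\lambda(x_2-\lambda)r^{-1/2}\geq\lambda_0\tau r^{1/2},\qquad|h(x)|\geq\tau r^{3/2}/C.
\]
Both bounds dominate the error $Cr^{2/5}$ in \eqref{ab}. Hence
\begin{equation}\label{margin}
\begin{aligned}
&a>a',\quad b>|b'|,\quad s\geq1&&\text{on }G\cap S_1,\\
&c'>c\geq1&&\text{on }G\cap S_3.
\end{aligned}
\end{equation}
Adding \eqref{df} and \eqref{dg}, we obtain for $F=F_\lambda$
\begin{equation}\label{dF}
\Delta F\geq(\chi_G-r^{-10})F\quad\text{in }H_\lambda.
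\end{equation}
Among the functions that define $f$ and $g$, the function $-b-b'$ is even across $\partial H_\lambda$, and all the others vanish there. So the even extension of $F$ satisfies \eqref{dF} in $\R^n$, with evenly extended coefficients.

\emph{Step 3.} Let $p\in\overline{H}_\lambda$ with $\rho=r(p)\geq R$, and let $M=\sup_{B_{\rho/2}(p)\cap H_\lambda}F$. Testing \eqref{dF} with a cutoff function gives $\int_{G\cap B_{\rho/4}(p)}F\leq C\rho^{n-2}M$. The part of $B_{\rho/4}(p)\cap H_\lambda\cap\{r\geq R\}$ outside $G$ has measure at most $C\tau\rho^n$. By the mean value inequality,
\[
F(p)\leq C(n)(\tau+R^{-2})M.
\]
The number $S=\sup F/r^2$ is finite, and we have shown $S\leq C(n)(\tau+R^{-2})S$. So $S=0$.
\end{proof}

\begin{prop}\label{sym}
If $u\in\A_K$, then $a$ and $c$ are even in $x_2$, and $b$ is odd. Moreover $\partial_2a>0>\partial_2c$ in $\{x_2>0\}$, and $\partial_2b>0$ in $\R^n$.
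\end{prop}

\begin{proof}
Suppose $F_\lambda\equiv0$ for some $\lambda>0$. By \eqref{margin}, none of the functions \eqref{four} vanishes identically. By Lemma \ref{coop} and the strong maximum principle, all four are positive in $H_\lambda$. The functions $a-a'$, $b-b'$ and $c'-c$ vanish on $\partial H_\lambda$, so by Hopf's lemma their $x_2$ derivatives are positive there. The function $b+b'$ has zero normal derivative, so by Hopf's lemma it is positive on $\partial H_\lambda$.

Let $\lambda^*$ be the infimum of those $\bar\lambda>0$ such that $F_\lambda\equiv0$ for all $\lambda\geq\bar\lambda$ and all $u\in\A_K$. It is finite, because the hypothesis of Lemma \ref{far1} is vacuous for large $\lambda$.

Assume $\lambda^*>0$. By Lemma \ref{far1} there are $\lambda_m\uparrow\lambda^*$, $u^m\in\A_K$ and $x_m\in H_{\lambda_m}$, with $r(x_m)$ bounded, such that one of the functions \eqref{four} is negative at $x_m$. After translations along $\Sigma$ and passing to a subsequence, $x_m\to\bar x$ and $u^m\to u\in\A_K$. The limit $\Phi$ of that function satisfies $\Phi(\bar x)\leq0$, and $F_{\lambda^*}\equiv0$ for $u$. By the first paragraph, $\bar x\in\partial H_{\lambda^*}$ and $\Phi$ is not $b+b'$. The mean value theorem then gives $\partial_2\Phi(\bar x)\leq0$, a contradiction.

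Hence $\lambda^*=0$. With $\lambda=0$ we get $a\geq a'$, $b\geq|b'|$ and $c\leq c'$ in $\{x_2>0\}$. The same inequalities for the solution $(u_2',u_1',u_3')\in\A_K$ read $a'\geq a$, $-b'\geq|b|$ and $c'\leq c$. So $a=a'$, $c=c'$ and $b=-b'$.

The signs of the derivatives in $\{x_2>0\}$ were found in the first paragraph. On $\{x_2=0\}$, $\partial_2b>0$ by Hopf's lemma for the second equation in \eqref{abc}.
\end{proof}

\section{Sliding and uniqueness}

Let $u,u'\in\A_K$ and $t>0$. In this section $a,b,c$ refer to the translate $u(\cdot+te_1)$, and $a',b',c'$ refer to $u'$. We work in $H=\{x_2>0\}$, where $b,b'>0$. Put
\[
\alpha=(a'-a)^+,\quad\beta=(b'-b)^+,\quad N^2=\alpha^2+\beta^2+g^2,\quad\varrho=\max\{|\zeta|,|\zeta+t|\}.
\]
The layers of the two solutions now overlap along $\Gamma_{12}$, so the pointwise argument of Lemma \ref{far1} does not apply. We use test functions of Brezis--Oswald type \cite{BO}.

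\begin{lem}\label{far2}
For each $t_1>0$ there is $R$ such that the following holds for all $t\geq t_1$. If $N=0$ in $H\cap\{\varrho\leq R\}$, then $N\equiv0$.
\end{lem}

\begin{proof}
Again we choose $\tau=\tau(n)$ small and then $R$ large.

\emph{Step 1: $a'c\leq\varrho^{-15}$ where $\varrho\geq R$.} Otherwise $a',c>\varrho^{-17}$ at some point $x$.

If $x_1\geq-t/2$, then $\varrho=|\zeta+t|$ and $\dist(x+te_1,S_3)\geq t_1/2$. This contradicts Lemma \ref{small}.

If $x_1<-t/2$, then $\varrho=|\zeta|$, and by Lemma \ref{small} the point $x$ is within distance $o(1)$ of $S_1$. Hence $|\zeta+t|\geq x_2\geq\varrho/2$, and again $\dist(x+te_1,S_3)\geq t_1/2$. This contradicts the same lemma.

\emph{Step 2.} On $G=\{x_2\geq\tau\varrho,\ \varrho\geq R\}$, \eqref{dh} gives $h(x+te_1)-h(x)\geq\frac34t_1\tau\varrho^{1/2}$. By \eqref{ab}, at each point of $G$,
\begin{equation}\label{dich}
\text{either}\quad a\geq a'+2\ \text{ and }\ b>b',\qquad\text{or}\quad c'\geq c+1.
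\end{equation}
In the first case $\alpha=\beta=0$ and $s\geq1$. In the second, $g=0$ and $c'^2-c^2\geq1$.

\emph{Step 3.} Let $\eta=(\varrho+|x''|)^{-n-2}$. Then $|\nabla\eta|\leq C\eta/\varrho$. Since $N\leq C\varrho^{3/2}$,
\[
J=\int_H\eta^2\varrho^{-2}N^2<\infty,
\]
and the integrations by parts below are justified by truncating $\eta$.

Let $\varphi$ be $a$ or $b$, and write its equation as $\Delta\varphi=V\varphi$. By Proposition \ref{sym}, $\psi=\varphi'/\varphi$ is smooth, positive and even in $x_2$. It satisfies $\operatorname{div}(\varphi^2\nabla\psi)=\varphi\varphi'(V'-V)$. Multiply by $\eta^2(\psi-\psi^{-1})^+$ and use $(\psi-\psi^{-1})^+\leq2(\psi-1)^+$. This gives
\begin{equation}\label{picone}
\frac12\int_H\eta^2\varphi^2|\nabla(\psi-1)^+|^2+\int_H\eta^2(V'-V)(\varphi'^2-\varphi^2)^+\leq CJ.
\end{equation}
Put $P=a'^2-a^2$ and $Q=b'^2-b^2$. When we add \eqref{picone} for $a$ and for $b$, the second integrands sum to $\eta^2$ times
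\[
\tfrac14(P-Q)(P^+-Q^+)+(c'^2-c^2)(P^++Q^+).
\]
The first term is nonnegative. By \eqref{dich}, the second is at least $\chi_G(\alpha^2+\beta^2)-4a'cg(\alpha+\beta)$.

We also test \eqref{dg} with $\eta^2g$. There is no boundary term, because $c-c'$ is even. Using Step 1 and \eqref{dich}, we arrive at
\begin{equation}\label{energy}
\int_H\eta^2\mathcal D+\int_G\eta^2N^2\leq CJ,\qquad
\mathcal D=a^2\Big|\nabla\frac\alpha a\Big|^2+b^2\Big|\nabla\frac\beta b\Big|^2+|\nabla g|^2.
\end{equation}

\emph{Step 4.} If $w\geq0$ is nondecreasing on $(0,2L)$, then
\[
\int_0^Lw\,\Phi^2\leq4L^2\int_0^{2L}w\,\dot\Phi^2+2\int_L^{2L}w\,\Phi^2.
\]
To see this, write $\Phi(y)=\Phi(y')-\int_y^{y'}\dot\Phi$ for $y<L<y'$, and use that $w(y)\leq w$ on $[y,y']$.

Apply this on each line parallel to $e_2$, with $L=2\tau\varrho(x_1,0)$ and $(w,\Phi)=(a^2,\alpha/a)$, $(b^2,\beta/b)$, $(1,g)$. The weights are nondecreasing by Proposition \ref{sym}. On $\{0<x_2<2L\}$ the functions $\varrho$ and $\eta$ are comparable to their values at $x_2=0$. Points with $x_2\geq L$ and $N\neq0$ lie in $G$. Therefore, by \eqref{energy},
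\[
J\leq C\tau^2\int_H\eta^2\mathcal D+CR^{-2}\int_G\eta^2N^2\leq C(n)(\tau^2+R^{-2})J,
\]
and $J=0$.
\end{proof}

\begin{prop}\label{unique}
The set $\A_K$ has at most one element.
\end{prop}

\begin{proof}
Suppose $N\equiv0$ for some $t>0$. By Lemma \ref{coop}, the functions $a-a'$, $b-b'$ and $c'-c$ are positive in $H$; they do not vanish identically because of \eqref{ab} and \eqref{dh}. On $\partial H$, Hopf's lemma gives $\partial_2(b-b')>0$. It also gives $a-a'>0$ and $c'-c>0$ there, since these two functions are even.

Because $\varrho\geq t/2$, Lemma \ref{far2} shows that $N\equiv0$ for all large $t$ and all $u,u'\in\A_K$. Let $t^*$ be the infimum of those $\bar t>0$ such that this holds for all $t\geq\bar t$.

If $t^*>0$, Lemma \ref{far2} provides $t_m\uparrow t^*$, pairs of solutions, and points $x_m\in H$ with $\varrho(x_m)$ bounded and $N(x_m)>0$. Translate along $\Sigma$ and pass to the limit. As in Proposition \ref{sym}, we contradict the strict inequalities of the first paragraph.

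So $t^*=0$, and $a\geq a'$, $b\geq b'$, $c\leq c'$ in $H$ for $t=0$. Exchanging $u$ and $u'$ gives equality, and Proposition \ref{sym} extends it to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.6]{BTWW} there is a solution with $n=2$, $k=3$ and growth rate $3/2$. By Theorem \ref{asym} it can be normalized to satisfy \eqref{AK}. Call it $Y^*$. The sets $\A_K$ increase with $K$, so $Y^*$ is unique by Proposition \ref{unique}.

In any dimension, if (i) fails, Theorems \ref{known} and \ref{asym} allow us to assume $u\in\A_K$. For large $K$ this set also contains $Y^*(x_1,x_2)$, and Proposition \ref{unique} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose $\sigma_\kappa\to0$ so slowly that $\kappa\sigma_\kappa^5\to\infty$ and $\sigma_\kappa^{-3/2}u_\kappa(\sigma_\kappa x)\to Y$ uniformly in $B_1$. Apply Proposition \ref{iterate} to these maps. We get $p_\kappa\to0$ such that a subsequence of $\kappa^{3/10}u_\kappa(p_\kappa+\kappa^{-1/5}x)$ converges in $C^2_{loc}$ to a nonnegative entire solution $v$, with $|v-Y|=O(|x|)$ at infinity.

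Theorem \ref{main} applies to the nontrivial components of $v$. The behavior at infinity fixes the scaling and the rotation, so $v$ is a translate of $(Y^*,0,\dots,0)$. We absorb the translation in $p_\kappa$.
\end{proof}

\begin{rem}\label{minimal}
Let $u_\kappa$ be a nonnegative minimizer of $\int_{B_1}\sum|\nabla u_i|^2+\kappa\sum_{i<j}u_i^2u_j^2$ with boundary values $Y$. Any limit as $\kappa\to\infty$ is segregated and has Dirichlet energy at most that of $Y$. Since $Y$ is the unique segregated minimizer \cite{WZ}, $u_\kappa\to Y$. By Theorem \ref{local}, $Y^*(x_1,x_2)$ is a limit of minimizers. Hence it minimizes the energy under compactly supported perturbations in every $\R^n$.
\end{rem}

It remains to prove Theorem \ref{decay}. From now on $k$ is again arbitrary.

\section{An approximate comparison principle}\label{sec:barrier}

We show that $\hat u_i$ is superharmonic up to an error
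\[
\delta=\omega^{0.95},
\]
when it is compared with functions whose gradient does not vanish.

The barriers are built from the one dimensional solution \cite{BLWZ}. This is a pair $U(t)$, $V(t)=U(-t)$ with $U''=UV^2$, $U>0$, $U'>0$, $U(-\infty)=0$ and $U'(+\infty)=1$. From the equation, $U,U',U''\leq Ce^{t}$ for $t\leq0$, and $|U-t^+|\leq C$. Multiplying the equation by $2U'$, integrating from $-\infty$ and using that $V$ decreases, we get $U'\geq UV$. It follows that
\begin{equation}\label{1d}
U\leq C(1+t^+)U',\qquad|U-tU'|+t^2U''\leq C(1+t^-)^3U'.
\end{equation}

\begin{lem}\label{barrier}
Let $u$ solve \eqref{eqk} in $B_1$ with $|u|\leq M$. Let $A\geq1$ and $\kappa\geq\kappa_0(n,k,M,A)$. Let $B=B_\rho(p)\subset B_{3/4}$ and $\delta/\rho\leq\ell\leq1$. Suppose that $\varphi\in C^4(\overline B)$ satisfies
\begin{equation}\label{test}
\Delta\varphi\geq0,\qquad|\nabla\varphi|\geq\ell/A,\qquad|D^j\varphi|\leq A\ell\rho^{1-j}\quad(1\leq j\leq4).
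\end{equation}
Then for every $i$,
\[
\min_{\overline B}(\hat u_i-\varphi)\geq\min_{\partial B}(\hat u_i-\varphi)-\delta.
\]
\end{lem}

\begin{proof}
Put $v=(\sum_{j\neq i}u_j^2)^{1/2}$ and $w=u_i-v$. Then
\[
\Delta u_i=\kappa u_iv^2,\qquad\Delta v\geq\kappa u_i^2v.
\]
By Lemma \ref{seg}, at each point at most one component exceeds $\omega^{0.98}$. So $w=\hat u_i+O(\omega^{0.98})$. The same lemma gives
\begin{equation}\label{alt}
\max\{u_i,v\}\geq k\omega^{0.98}\quad\Longrightarrow\quad\min\{u_i,v\}\leq\omega^{20}.
\end{equation}

Suppose the conclusion fails. Let $\psi=\varphi+\omega^{0.96}\rho^{-2}|x-p|^2+\text{const}$, with the constant chosen so that $\min_{\overline B}(w-\psi)=0$. Then $w-\psi\geq\delta/2$ on $\partial B$. The function $\psi$ satisfies \eqref{test} with $2A$ in place of $A$, and $\Delta\psi\geq\omega^{0.96}\rho^{-2}$.

At a minimum point $\bar x$ we have $\omega^{0.96}\leq\Delta w\leq\kappa u_iv^2$. By \eqref{alt}, $|\psi(\bar x)|=|w(\bar x)|\leq\delta$. Hence $|\psi|\leq C\ell\rho$ in $B$.

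\emph{Step 1: the barriers.} For $|\sigma|\leq\delta/4$ put $\Psi=\psi+\sigma$ and
\[
m=-\frac{\nabla\psi\cdot\nabla\log|\nabla\psi|}{6|\nabla\psi|^2},\qquad\lambda=|\nabla\psi|^{1/2}e^{m\Psi}.
\]
We have $|D^jm|\leq C\ell^{-1}\rho^{-1-j}$ for $j\leq2$. So $\lambda$ is comparable to $\ell^{1/2}$, and $|D^j\lambda|\leq C\lambda\rho^{-j}$ for $j\leq2$. The choice of $m$ gives
\begin{equation}\label{eik}
|\nabla\psi-\Psi\nabla\log\lambda|^2=|\nabla\psi|^2(1+4m\Psi)+O(\Psi^2\rho^{-2})=\lambda^4+O(\Psi^2\rho^{-2}).
\end{equation}
Define
\[
t=\frac\Psi{\omega\lambda},\qquad P=\omega\lambda U(t),\qquad Q=\omega\lambda V(t).
\]
Then $|P-\Psi^+|+|Q-\Psi^-|\leq C\omega$. Direct differentiation gives
\[
\Delta P=U'\Delta\psi+(U-tU')\,\omega\Delta\lambda+\frac{U''}{\omega\lambda}|\nabla\psi-\Psi\nabla\log\lambda|^2,
\]
and the same formula holds for $Q$ with $V$ in place of $U$. Since $\kappa PQ^2=\lambda^3U''/\omega$, \eqref{1d} and \eqref{eik} yield
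\begin{align}
\Delta P-\kappa PQ^2&\geq\rho^{-2}\big(\omega^{0.96}-C\omega(1+t^-)^3\big)U',\label{dP}\\
\kappa P^2Q-\Delta Q&\geq\rho^{-2}\big(\omega^{0.96}-C\omega(1+t^+)^3\big)|V'|.\label{dQ}
\end{align}
By \eqref{1d} we also have $P\leq CU'$ and $Q\leq C|V'|$.

\emph{Step 2: sliding.} Let $\tau=\omega^{10}$. We claim that
\begin{equation}\label{strict}
u_i>P-\tau,\qquad v<Q+\tau
\end{equation}
at every point where $w-\Psi\geq\delta/4$.

If $\Psi\geq-\delta/8$, then $u_i\geq\Psi^++\delta/8>P$, and $v\leq\omega^{20}$ by \eqref{alt}. If $\Psi<-\delta/8$, then $t\leq-\omega^{-0.05}/C$, so $P<\tau$. In this case either $v<k\omega^{0.98}<Q$, or by \eqref{alt} $v=u_i-w\leq\omega^{20}+\Psi^--\delta/4<Q$. The claim follows.

Thus \eqref{strict} holds in $\overline B$ for $\sigma=-\delta/4$, and on $\partial B$ for all $\sigma$. It fails at $\bar x$ for $\sigma=\delta/4$, since it implies $w\geq\Psi-C\omega$. At the first value of $\sigma$ for which it fails, the weak inequalities hold in $B$, and one of them is an equality at an interior point $x_0$.

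\emph{Step 3: the contact point.} Suppose $u_i=P-\tau$ at $x_0$. Then $P>\tau$, so $t^-\leq C|\log\omega|$. Moreover
\[
\Delta P\leq\Delta u_i\leq\kappa P(Q+\tau)^2\leq\kappa PQ^2+C\omega^6U'.
\]
This contradicts \eqref{dP}.

Suppose $v=Q+\tau$ at $x_0$. Then
\begin{equation}\label{contact}
\Delta Q\geq\Delta v\geq\kappa\big((P-\tau)^+\big)^2(Q+\tau).
\end{equation}
Assume that $t\geq C_1|\log\omega|$ with $C_1$ large. Since $\ell,\rho\geq\omega$, we have $P\geq\omega^{3/2}/C$, so the right side of \eqref{contact} is at least $\omega^9/C$. On the other hand, $\Delta Q\leq\omega^{10}$ by the exponential decay of $V,V',V''$. This is impossible, so $t^+\leq C_1|\log\omega|$. Now \eqref{contact} gives $\Delta Q\geq\kappa P^2Q-C\omega^6|V'|$, which contradicts \eqref{dQ}.
\end{proof}

\begin{rem}\label{classS}
The lemma also yields the local form of the result of \cite{DWZ} used in Theorem \ref{known}, by an argument from \cite{IS}. Let $w$ be a locally uniform limit of $\hat u_i$ as $\kappa\to\infty$. If $w$ is not superharmonic, it is touched strictly from below at some point $x_0$ by a quadratic polynomial with positive Laplacian and invertible Hessian. By Lemma \ref{barrier}, the contact point is the critical point of the polynomial, and the same is true for all small translates of the polynomial. Hence $w(x)-w(y)\geq-C|x-y|^2$ for $x,y$ near $x_0$. So $w$ is constant near $x_0$, which is incompatible with the touching.
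\end{rem}

\section{Uniform convergence of the blow up sequence}\label{sec:blowup}

We prove Theorem \ref{decay} by contradiction. Fix $\theta$, and take a sequence of solutions which satisfy the hypotheses with $\eps\to0$, but not the conclusion. The constant $C_0$ will be determined by the proof, independently of $\theta$. We omit the index of the sequence and pass to subsequences freely. Note that $\eps\geq\omega^{0.9}$, so $\delta=o(\eps)$.

Call a ball $B\subset B_{3/4}$ \emph{regular} if in $B$ we have $Z_i=h^+$, $Z_j=h^-$ and all other components of $Z$ vanish. Here $h=x_2$ if $Z=X$. If $Z=Y$, we require $B\cap\Sigma=\emptyset$, and $h$ is a branch of $\Im\zeta^{3/2}$.

\begin{lem}\label{harm}
In a regular ball, $w_\eps=(u_i-u_j-h)/\eps$ converges locally uniformly to a harmonic function $w$ with $|w|\leq1$. Moreover $\min\{u_i,u_j\}$ and $u_l$, for $l\neq i,j$, are $o(\eps)$ locally uniformly.
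\end{lem}

\begin{proof}
We have $|w_\eps|\leq1$, and $\min\{u_i,u_j\}\leq\omega^{0.98}$ by Lemma \ref{seg}. On compact subsets of $\{h\neq0\}$, the same lemma shows that all components but one are at most $\omega^{20}$. So $\Delta w_\eps\to0$ there, and $w_\eps$ converges locally uniformly in $\{h\neq0\}$.

For $l\neq i,j$ the function $u_l/\eps$ is subharmonic, bounded, and tends to $0$ almost everywhere. So it tends to $0$ locally uniformly in $B$. Hence
\[
w_\eps=(\hat u_i-h)/\eps+o(1)=-(\hat u_j+h)/\eps+o(1).
\]
Let $\underline w\leq\overline w$ be the lower and upper half-relaxed limits of $w_\eps$. Let $B'\Subset B$ be a ball and $\Pi$ a harmonic polynomial with $\Pi<\underline w$ on $\partial B'$. Lemma \ref{barrier} with $\varphi=h+\eps\Pi$ gives $\Pi\leq\underline w$ in $B'$. So $\underline w$ is superharmonic. Using $\hat u_j$ in the same way, $\overline w$ is subharmonic.

Then $\overline w-\underline w$ is nonnegative, subharmonic and zero almost everywhere. It therefore vanishes, and the lemma follows.
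\end{proof}

If $Z=X$, choose $\mu$ and $T$ with $\mu(Tx)_2=x_2+\eps(w(0)+\nabla w(0)\cdot x)$. Interior estimates for $w$ then give the conclusion of Theorem \ref{decay}, which is a contradiction.

From now on $Z=Y$. The limits $w$ fit together to form a bounded two-valued harmonic function in $B_{3/4}\setminus\Sigma$. Like $h$, it changes sign around $\Sigma$.

\begin{lem}\label{expand}
In $B_{1/2}$, $w$ is the sum of a function of the form \eqref{jacobi} and a remainder bounded by $C(n)|x|^{5/2}$. The coefficients $\alpha_0,\alpha_1,\alpha_2$ are bounded by $C(n)$.
\end{lem}

\begin{proof}
Bounded subharmonic functions extend across $\Sigma$. Applied to $w^2$, this bounds $\nabla w$ in $L^2_{loc}$. Applied to $|w(\cdot+y)-w|$ with $y\in\Sigma$, it then bounds $\nabla_{x''}w$ in $L^\infty_{loc}$. Repeating the argument, all derivatives of $w$ in $x''$ are locally bounded.

The function $W(\xi,x'')=w(\xi^2,x'')$, $\xi\in\mathbb C$, is single valued, bounded and odd in $\xi$. It satisfies
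\[
\Delta_\xi W=-4|\xi|^2\Delta_{x''}W,
\]
also across $\xi=0$, and so do its derivatives in $x''$. By elliptic regularity in $\xi$, $W$ is smooth with universal bounds. Since $\Delta_\xi W=O(|\xi|^3)$, the cubic part of $W$ in $\xi$ is harmonic. Taylor's formula gives
\[
W=\Im\big[(\alpha_0+\alpha_1\cdot x'')\xi+\alpha_2\xi^3\big]+O\big(|\xi||x''|^2+|\xi|^3|x''|+|\xi|^5\big).\qedhere
\]
\end{proof}

Choose $\mu=1+\eps\Re\alpha_2$ and a rigid motion $T$, within $C\eps$ of the identity, with
\[
\zeta\circ T=\zeta+\tfrac23\eps\big(\alpha_0+\alpha_1\cdot x''+i\zeta\Im\alpha_2\big)+O(\eps^2).
\]
Put $\tilde Y=\mu Y\circ T$ and $D=|u-\tilde Y|$. By Lemmas \ref{harm} and \ref{expand}, there is $C_1=C_1(n)$ such that
\begin{equation}\label{off}
\begin{aligned}
D&\leq C_1\eps&&\text{in }B_1,\\
D&\leq\big(C_1|x|^{5/2}+o(1)\big)\eps&&\text{locally uniformly in }B_{1/2}\setminus\Sigma.
\end{aligned}
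\end{equation}
The following lemma excludes concentration on $\Sigma$. It gives the desired contradiction and completes the proof of Theorem \ref{decay}.

\begin{lem}
For small $\eps$, $\sup_{B_\theta}D\leq C(n)\theta^{5/2}\eps$.
\end{lem}

\begin{proof}
Take a continuous function on $\partial B_{2\theta}$ that equals $C_1+2$ near $\Sigma$, equals $(8C_1+3)\theta^{5/2}$ outside a set of very small measure, and lies between these two values. (We may enlarge $C_1$ so that $C_1\geq1$.) Approximate its harmonic extension by a harmonic polynomial $\Theta$. By \eqref{off}, we can arrange that
\begin{gather*}
\Theta\geq\theta^{5/2}\ \text{ in }B_{2\theta},\qquad\Theta\leq C(n)\theta^{5/2}\ \text{ in }B_\theta,\\
D\leq\eps(\Theta-\theta^{5/2})\ \text{ in a fixed neighborhood of }\partial B_{2\theta}\text{, for small }\eps.
\end{gather*}
In the rest of the proof, constants may depend on $\theta$ and $\Theta$.

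Let $\tilde r$ be the distance to the spine of $\tilde Y$, and put
\[
\Psi=\omega^{0.92}\tilde r^{\,0.01}-\eps\Theta,\qquad\text{so that}\qquad\Delta\Psi=10^{-4}\omega^{0.92}\tilde r^{\,-1.99}.
\]
It suffices to show that $D+\Psi\leq0$ in $B_{2\theta}$. Suppose instead that $D+\Psi$ has a positive maximum at $p$. Since $\omega^{0.92}=o(\eps)$, the point $p$ stays at a fixed distance from $\partial B_{2\theta}$, and $D(p)\geq\eps/C$. Along a subsequence, one of the following cases occurs.

\emph{Case 1: $\tilde r(p)^{3/2}=o(\eps)$.} Then $|\tilde Y|=o(\eps)$ in $B_{\omega/2}(p)$, and $u_i(p)\geq\eps/C$ for some $i$. By Lemma \ref{seg}, in this ball
\[
D=u_i+\Big(\sum_{j\neq i}\tilde Y_j-\tilde Y_i\Big)+O(\omega^{20}).
\]
Both $u_i$ and the function in parentheses are subharmonic. So the mean of $D+\Psi$ over the ball exceeds its value at $p$ by at least $\omega^{2.92}/C-C\omega^{20}>0$. This contradicts maximality.

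\emph{Case 2: $\tilde r(p)^{3/2}\geq\eps/C$.} Let $\rho=\tilde r(p)/C_2$, with $C_2$ so large that $B=B_\rho(p)$ lies in $B_{2\theta}$ and meets at most two sectors of $\tilde Y$. In $B$ we have $\tilde Y_i=\tilde h^+$ and $\tilde Y_j=\tilde h^-$, where $\tilde h$ is harmonic, $|\nabla\tilde h|\geq\rho^{1/2}/C$ and $|D^l\tilde h|\leq C\rho^{3/2-l}$ for $l\le4$.

If $z\in[0,\infty)^k$ has at most one nonzero entry, then $|z-\tilde Y|=\max\{\tilde h-\hat z_i,-\tilde h-\hat z_j\}$. By Lemma \ref{seg},
\[
D=\max\{\tilde h-\hat u_i,\,-\tilde h-\hat u_j\}+O(\omega^{0.98})\quad\text{in }B.
\]
By symmetry we may assume that the first term is the larger one at $p$. Put
\[
\varphi=\tilde h+\Psi-C_3^{-1}\omega^{0.92}\rho^{-1.99}|x-p|^2.
\]
This function is subharmonic in $B$ if $C_3$ is large. Since $\omega^{0.92}=o(\rho^{3/2})$ and $\eps=o(\rho^{1/2})$, it satisfies \eqref{test} with $\ell=\rho^{1/2}$ and a fixed $A$. Also $\ell\rho\geq\eps/C\geq\delta$.

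By the maximality of $D+\Psi$ at $p$,
\[
\min_{\partial B}(\hat u_i-\varphi)\geq(\hat u_i-\varphi)(p)+C_3^{-1}\omega^{0.92}\rho^{0.01}-C\omega^{0.98}.
\]
Lemma \ref{barrier} now gives $\omega^{0.92}\rho^{0.01}\leq C\omega^{0.95}$. This is impossible, because $\rho\geq\omega$.
\end{proof}

\end{document}
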